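# Symmetry breaking and multiplicity one for arbitrary reductive pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G'$ be a reductive subgroup of a real reductive group $G$, and assume that $G'_{\mathbb C}$ contains no nontrivial normal subgroup of $G_{\mathbb C}$. Symmetry breaking operators from a representation $\Pi$ of $G$ to a representation $\pi$ of $G'$ are linear forms on a module $M(\Pi,\pi)$ over the centralizer algebra $U(\mathfrak g_{\mathbb C})^{G'}$.

We prove that this module has no repeated composition factor if $\Pi$ and $\pi$ are tempered and their continuous parameter avoids finitely many hyperplanes. Moreover, distinct members of a Vogan packet have no composition factor in common. No hyperplane has to be avoided for limits of discrete series or for complex groups. For these parameters, this extends the multiplicity one theorem and the uniqueness assertion of the local Gross–Prasad conjecture to all such pairs, including those with infinite multiplicities.

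## 1. Introduction

When an irreducible representation $\Pi$ of a group $G$ is restricted to a subgroup $G'$, one asks how often an irreducible representation $\pi$ of $G'$ occurs in it. For real reductive groups the answer is recorded by the space

$$\operatorname{Hom}_{G'}(\Pi^\infty,\pi^\infty)$$

of *symmetry breaking operators* between the smooth globalizations. Its dimension is at most one for $(O(p+1,q),O(p,q))$ and for the analogous special orthogonal, unitary and general linear pairs [AG, SZ]. Kobayashi and Speh [KS] determined all such operators between spherical principal series of $(O(n+1,1),O(n,1))$. The local Gross–Prasad conjecture [GP, GGP] refines multiplicity one: only one member of a tempered Vogan packet carries a symmetry breaking operator. Over $\mathbb R$ this uniqueness is proved in [He, BP, Luo].

Such pairs are rare. By the criteria of Kobayashi and Oshima [KO], multiplicities are bounded only for a short list of pairs, and for most pairs they can be infinite. In this article we show that both uniqueness statements hold for general pairs, once multiplicities are counted over the centralizer algebra.

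Let $G\supset G'$ be the groups of real points of connected reductive algebraic groups, with compatible maximal compact subgroups $K\supset K'$. We assume that

$$G'_{\mathbb C}\ \text{contains no nontrivial normal subgroup of}\ G_{\mathbb C}.\tag{1.1}$$

This holds for every proper reductive subgroup if $G_{\mathbb C}$ is simple and adjoint. It also holds for the diagonal in $G'\times\dots\times G'$ if $G'$ is adjoint. Define the *multiplicity module*

$$M(\Pi,\pi):=H_0(\mathfrak g'_{\mathbb C},K';\,\Pi_K\otimes\pi^\vee_{K'}).$$

The algebra $U(\mathfrak g_{\mathbb C})^{G'}$ acts on it through $\Pi_K$. Restriction to finite vectors gives an equivariant inclusion

$$\operatorname{Hom}_{G'}(\Pi^\infty,\pi^\infty)\subset M(\Pi,\pi)^*.\tag{1.2}$$

If $\Pi$ and $\pi$ are irreducible and tempered, then $\Pi\boxtimes\pi^\vee$ is a summand of a representation $\operatorname{Ind}_{MAN}^{G\times G'}(\sigma\otimes e^\nu)$. Here $\sigma$ is a limit of discrete series, a term that includes the discrete series, and $\nu\in\sqrt{-1}\,\mathfrak a^*$. Definition 2.4 attaches to $MA$ an explicit finite set of linear hyperplanes in $\mathfrak a^*$. We say that $(\Pi,\pi)$ is *off the walls* if it has such a description with $\nu$ on none of them. There are no walls if $\Pi$ and $\pi$ are limits of discrete series, or if $G'\subset G$ are complex groups.

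**Theorem 1.1** (multiplicity one, see Theorem 2.5). *Assume (1.1). Let $\Pi$ and $\pi$ be irreducible tempered representations, with $(\Pi,\pi)$ off the walls. Then $M(\Pi,\pi)$ is a $U(\mathfrak g_{\mathbb C})^{G'}$-module of finite length whose composition factors are pairwise non-isomorphic.*

Each class in $H^1(\mathbb R,G')$ gives a pure inner form of the pair $(G,G')$. All these forms have the same centralizer algebra. By a *Vogan packet* we mean the union, over these forms, of the $L$-packets with a given Langlands parameter.

**Theorem 1.2** (uniqueness in Vogan packets, see Theorem 2.5). *Assume (1.1). Let $\{(\Pi_i,\pi_i)\}$ be a tempered Vogan packet off the walls. Then every simple $U(\mathfrak g_{\mathbb C})^{G'}$-module $S$ satisfies*

$$\sum_i\,[M(\Pi_i,\pi_i):S]\le 1 .$$

Thus any one composition factor of a multiplicity module determines both the real form and the member of the packet. Dualizing by (1.2), we obtain:

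**Corollary 1.3.** *In the setting of Theorem 1.2, every finite-dimensional $U(\mathfrak g_{\mathbb C})^{G'}$-stable subspace of $\bigoplus_i\operatorname{Hom}_{G'_i}(\Pi_i^\infty,\pi_i^\infty)$ has pairwise non-isomorphic composition factors.*

Two extreme cases were known.

- For the Gross–Prasad pairs of codimension one, the centralizer algebra is generated by the centers of the two enveloping algebras (see [Kn]). It therefore acts by scalars, and Theorem 1.2 becomes $\sum_i\dim M(\Pi_i,\pi_i)\le1$.
- For compact $G'$, the module $M(\Pi,\pi)$ is simple or zero. This goes back to Harish-Chandra (see [LM]).

For general pairs, Kitagawa proved that the length of $M(\Pi,\pi)$ is finite and uniformly bounded [Ki1], and used this to characterize bounded multiplicities [Ki2]. He also studied irreducibility for discretely decomposable restrictions [Ki3]. Januszewski [Ja] gives conditions under which the coinvariants of a cohomologically induced module are at most one-dimensional.

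Some hypotheses are necessary. The pair $(SL_2(\mathbb R)^2,SL_2(\mathbb R))$ violates (1.1). Its centralizer algebra acts by scalars, and multiplicity two occurs for unitary principal series [Re]. For reducible principal series, the points $L_{\rm even}$ of [KS] show that multiplicity two can also arise from special parameters. We do not know whether Theorem 1.1 holds for tempered representations on the walls. We prove uniqueness only, and make no claim about which multiplicity modules are nonzero.

The proof is geometric. The multiplicity module is the space of invariant sections of a holonomic $\mathcal D$-module on the flag variety. We show that a composition factor with invariant sections has a semistable point in its characteristic variety. We then show that, after a deformation in the continuous parameter, the characteristic cycle is reduced on the semistable locus.

Several ideas are borrowed.

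- Theorem 3.1 is a vanishing theorem of the kind found by McGerty and Nevins [MN]. Our proof adapts Vogan's lowest $K$-type argument [Vo], with a polytope like that of Špenko and Van den Bergh [SV].
- Characteristic varieties with a parameter go back to Kashiwara and Ginzburg [Ka, Gi].
- The graded algebra of Section 5.2 is a variant of the $\mathbb Z$-algebras used in [BPW].
- The specialization in Section 6 is Simpson's transcendence argument [Si].

The article is organized as follows. Section 2 states the general theorem and deduces it from Theorems 3.1 and 6.1, which are proved later. Section 3 treats invariant vectors under translation. Section 4 describes the semistable locus. Section 5 bounds the characteristic cycle for a transcendental parameter, and Section 6 specializes the parameter.

**Notation.** We write $[M:S]$ for the multiplicity of $S$ as a composition factor of $M$. From now on bold letters denote complex algebraic groups, and the corresponding German letters denote their Lie algebras.

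## 2. Multiplicity modules of standard representations

### 2.1. Notation and review of previous results

We work in a more general setting. Let $\mathbf G\supset\mathbf H$ be connected complex reductive groups, and let $\theta$ be an involution of $\mathbf G$ preserving $\mathbf H$. Fix a Cartan subalgebra $\mathfrak t_H$ of $\mathfrak h$, and let $\mathfrak t_{H,\mathbb R}$ be the real span of its cocharacters. For $\beta\in\mathfrak t_{H,\mathbb R}$ and an $\mathbf H$-module $E$, let $\rho_E(\beta)$ be half the sum of the positive eigenvalues of $\beta$ on $E$. We assume:

- **(H1)** $\kappa(\beta):=\rho_{\mathfrak g}(\beta)-2\rho_{\mathfrak h}(\beta)>0$ for all $\beta\neq0$.
- **(H2)** The points of a dense Zariski open subset of $\mathfrak h^\perp\subset\mathfrak g^*$ have trivial stabilizer in $\mathbf H$.

**Lemma 2.1.** *Under (1.1), the pair $\mathbf G=G_{\mathbb C}\times G'_{\mathbb C}$, $\mathbf H=\operatorname{diag}G'_{\mathbb C}$ satisfies (H1) and (H2).*

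*Proof.* Write $\mathfrak g_{\mathbb C}=\mathfrak g'_{\mathbb C}\oplus\mathfrak q$ as a $G'_{\mathbb C}$-module, and let $N$ be the kernel of the action on $\mathfrak q$. Its Lie algebra is an ideal of $\mathfrak g_{\mathbb C}$, so $N$ is finite by (1.1). Hence $N$ is central in $G'_{\mathbb C}$ and acts trivially on $\mathfrak g_{\mathbb C}$. By (1.1) again, $N=1$.

Now $\kappa=\rho_{\mathfrak q}$, and $\mathfrak q$ is faithful and self-dual. This gives (H1). Next, $\mathfrak h^\perp\simeq\mathfrak g'_{\mathbb C}\oplus\mathfrak q$. A generic point of the first summand is stabilized by a maximal torus, and this torus acts generically freely on $\mathfrak q$. This gives (H2). ∎

Let $X$ be the flag variety of $\mathbf G$, and put $n=\dim X$. Let $\mathbf T$ be the abstract Cartan group and $W$ the Weyl group. We normalize the line bundles $\mathcal O(\gamma)$ so that $\Gamma(X,\mathcal O(\gamma))$ has highest weight $\gamma$ when $\gamma$ is dominant. Let $\mathcal D_\lambda$ be the sheaf of twisted differential operators with infinitesimal character $\lambda\in\mathfrak t^*$. Tensoring with $\mathcal O(\gamma)$ changes $\lambda$ to $\lambda+\gamma$.

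Fix an involution $\vartheta$ of $\mathbf T$ that permutes the roots, such that every positive root $\alpha$ satisfies $\vartheta\alpha>0$ or $\vartheta\alpha=-\alpha$. In the second case $\alpha$ is called *real*. Fix also a rational dominant weight $\lambda_0$ with $\vartheta\lambda_0=\lambda_0$. We put $\mathfrak a^*=\{\nu\in\mathfrak t^*:\vartheta\nu=-\nu\}$.

**Definition 2.2.** A *datum* is a triple $(s,Q,\chi)$ with the following properties.

1. $s\in\mathbf H$ and $s\theta(s)=1$. We put $\theta_s=\operatorname{Ad}(s)\theta$, $\mathbf K=\mathbf G^{\theta_s}$ and $\mathbf K_H=\mathbf H^{\theta_s}$.
2. $Q\subset X$ is a $\mathbf K$-orbit on which $\theta_s$ induces the involution $\vartheta$ of $\mathbf T$.
3. $\chi$ is a character of $\mathbf T^\vartheta$ whose differential is the restriction of $\lambda_0-\rho$.

Two data are *equivalent* if $(s',Q')=(hs\theta(h)^{-1},hQ)$ for some $h\in\mathbf H$.

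We write $\mathfrak g=\mathfrak k+\mathfrak p$ and $\mathfrak h=\mathfrak k_H+\mathfrak p_H$ for the eigenspace decompositions under $\theta_s$. For every $\nu\in\mathfrak a^*$, the character $\chi$ defines a $\mathbf K$-equivariant twisted connection of rank one on $Q$. The inclusion $Q\subset X$ is affine, and the direct image of this connection is a $\mathcal D_{\lambda_0+\nu}$-module $\mathcal M_\nu$. The algebra $A=U(\mathfrak g)^{\mathbf H}$ acts on

$$M_\nu:=H_0\big(\mathfrak h,\mathbf K_H;\Gamma(X,\mathcal M_\nu)\big).$$

**Fact 2.3** ([HMSW], [KV, Ch. XI], [AC], [AT]).

1. *A representation unitarily induced from a limit of discrete series, with continuous parameter $\nu$, has Harish-Chandra module $\Gamma(X,\mathcal M_\nu)$ for suitable $\vartheta,\lambda_0$ and a suitable datum.*
2. *The pure inner forms coming from $\mathbf H$ correspond to the classes of elements $s$. The members of a tempered Vogan packet are the irreducible summands of modules $\Gamma(X,\mathcal M_{i,\nu})$ attached to one triple $(\vartheta,\lambda_0,\nu)$ and to pairwise inequivalent data.*

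### 2.2. The main theorem

Call a subspace of $\mathfrak t_H$ a *flat* if it is an intersection of kernels of $\mathfrak t_H$-weights of $\mathfrak g$. By (H1), the subspace $\{0\}$ is a flat, so every nonzero flat contains a flat of dimension one. Embed $\mathfrak t_H$ in $\mathfrak t$ by means of a Borel subalgebra. Let $\mathcal C\subset\mathfrak t$ be the finite set consisting of the coroots and the $W$-conjugates of rational generators of the one-dimensional flats.

**Definition 2.4.** The *walls* are the hyperplanes $\langle\nu,c\rangle=0$ in $\mathfrak a^*$, where $c\in\mathcal C$ and $\vartheta c=-c$. We consider two conditions on $\nu\in\mathfrak a^*$.

- **(N1)** If $c$ is a rational coweight and $\langle\nu,c\rangle\in\mathbb Q$, then $\langle\nu,c\rangle=0$.
- **(N2)** $\nu$ lies on no wall.

Condition (N1) holds for imaginary $\nu$, and also for very general complex $\nu$. There are no walls if $\vartheta=1$. For complex groups, $\mathbf G$ and $\mathbf H$ have two factors exchanged by $\theta$. Each $c\in\mathcal C$ then lies in one factor, so again there are no walls.

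**Theorem 2.5.** *Assume (H1) and (H2). Let $(s_i,Q_i,\chi_i)$ be finitely many pairwise inequivalent data, and let $\nu$ satisfy (N1) and (N2). Then the $A$-module $\bigoplus_iM_{i,\nu}$ has finite length and no repeated composition factor.*

*Proof of Theorems 1.1 and 1.2.* Take the pair of Lemma 2.1. We have $U(\mathfrak g)=U(\mathfrak g_{\mathbb C})\oplus\mathfrak hU(\mathfrak g)$ as $\mathbf H$-modules. Hence $A$ and $U(\mathfrak g_{\mathbb C})^{G'}$ induce the same operators on coinvariants. Both theorems now follow from Fact 2.3 and Theorem 2.5. ∎

### 2.3. Averaging and semistable modules

Fix a rational $W$-invariant inner product on $\mathfrak t_{\mathbb R}$. By (H1) there is $\kappa_0>0$ with $\kappa(\beta)\ge\kappa_0|\beta|$. Choose a rational $\vartheta$-fixed weight $\varepsilon$ such that:

- $|\varepsilon|<\kappa_0$;
- $\langle\varepsilon,\alpha^\vee\rangle>0$ for every positive non-real root $\alpha$;
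- $\langle\lambda_0+\varepsilon,c\rangle\ne0$ for every $c\in\mathcal C$ with $\vartheta c\neq-c$.

A generic perturbation of a small multiple of $\rho+\vartheta\rho$ has these properties. Let $\gamma$ be a positive multiple of $\lambda_0+\varepsilon$ that is a character of $\mathbf T$. We put

$$V=\Gamma(X,\mathcal O(\gamma)),\qquad \mathcal N(k)=\mathcal N\otimes\mathcal O(k\gamma),\qquad\Gamma_*(\mathcal N)=\bigoplus_{k\ge0}\Gamma(X,\mathcal N(k)).$$

For $x\in X$, let $\hat x\in V^*$ be a nonzero vector on the line given by evaluation at $x$.

**Definition 2.6.** A point $(x,\xi)\in X\times\mathfrak g^*$ is *semistable* if some $\mathbf H$-invariant polynomial on $\mathfrak g^*\times V^*$, homogeneous of positive degree on $V^*$, is nonzero at $(\xi,\hat x)$. A coherent $\mathcal D_\lambda$-module is *semistable* if its characteristic variety in $T^*X\subset X\times\mathfrak g^*$ contains a semistable point.

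Suppose that $\nu$ satisfies (N1). Then $\lambda_0+\nu+k\gamma$ is integrally dominant for $k\geq0$. By [BB], the functor $\Gamma$ is exact and sends simple modules to simple modules or to zero. A simple module with nonzero sections is determined by them.

For a datum, let $a:\mathbf H\times^{\mathbf K_H}X\to X$ be the action map. It is affine, with fiber $\mathbf H/\mathbf K_H$. Let $\widehat{\mathcal M}_\nu$ be the descent of $\mathcal O_{\mathbf H}\boxtimes(\mathcal M_\nu\otimes\det\mathfrak p_H)$, where $\det\mathfrak p_H$ is a character of $\mathbf K_H$ of order at most two. We put

$$\operatorname{Av}\mathcal M_\nu:=\mathcal H^0(a_+\widehat{\mathcal M}_\nu).$$

This is the geometric form of the Bernstein functor. It is an $\mathbf H$-equivariant regular holonomic module.

**Lemma 2.7.** *If $\nu$ satisfies (N1), then*

$$\Gamma_*(\operatorname{Av}\mathcal M_\nu)^{\mathbf H}\simeq H_0(\mathfrak h,\mathbf K_H;\Gamma_*(\mathcal M_\nu))$$

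*as graded modules over $U(\mathfrak g\ltimes V)^{\mathbf H}$, where $V$ acts by multiplication. In particular $\Gamma(X,\operatorname{Av}\mathcal M_\nu)^{\mathbf H}\simeq M_\nu$.*

*Proof.* The functor $a_+$ is computed by the relative de Rham complex, and it commutes with twisting by $\mathcal O(k\gamma)$. On global sections this complex is the relative Lie algebra cochain complex of $(\mathfrak h,\mathbf K_H)$ with coefficients in $\mathcal O(\mathbf H)\otimes\Gamma_*(\mathcal M_\nu)\otimes\det\mathfrak p_H$. Taking $\mathbf H$-invariants removes the factor $\mathcal O(\mathbf H)$. The top cohomology of the remaining complex is the space of coinvariants. The lemma follows because $\Gamma$ and $\mathbf H$-invariants are exact. ∎

We shall prove the following two statements under the hypotheses of Theorem 2.5.

- An equivariant coherent module with a nonzero invariant section is semistable (Theorem 3.1).
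- A simple semistable module occurs at most once in $\bigoplus_i\operatorname{Av}\mathcal M_{i,\nu}$ (Theorem 6.1).

*Proof of Theorem 2.5.* Let $S$ be a simple $(\mathfrak g,\mathbf H)$-module and let $0\ne v\in S^{\mathbf H}$. Then $S^{\mathbf H}=(U(\mathfrak g)v)^{\mathbf H}=Av$, so $S^{\mathbf H}$ is a simple $A$-module.

This module determines $S$. Indeed, the graph of an isomorphism $S_1^{\mathbf H}\simeq S_2^{\mathbf H}$ generates a submodule of $S_1\oplus S_2$ whose invariants are that graph. The submodule is proper, so it is the graph of an isomorphism $S_1\simeq S_2$.

Now apply the exact functor $\Gamma(X,\cdot)^{\mathbf H}$ to a composition series of $\bigoplus_i\operatorname{Av}\mathcal M_{i,\nu}$. By Lemma 2.7 we obtain a composition series of $\bigoplus_iM_{i,\nu}$, after omitting zero terms. The factors that survive are semistable by Theorem 3.1, and hence distinct by Theorem 6.1. ∎

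## 3. Translation of invariant vectors

In this section $\lambda=\lambda_0+\nu$, where $\nu$ satisfies (N1).

**Theorem 3.1.** *Let $\mathcal S$ be a coherent $\mathbf H$-equivariant $\mathcal D_\lambda$-module with $\Gamma(X,\mathcal S)^{\mathbf H}\ne0$. Then $\mathcal S$ is semistable.*

Choose positive roots for $\mathfrak h$, with half sum $\rho_H$ and Weyl group $W_H$. Consider the polytope

$$P=\sum_\delta\,[0,\tfrac12]\,\delta\ \subset\ \mathfrak t_{H,\mathbb R}^*,$$

where $\delta$ runs over the weights of $\mathfrak g$ with multiplicity. It is $W_H$-invariant, and $\max_{P}\langle\cdot,\beta\rangle=\rho_{\mathfrak g}(\beta)$.

**Proposition 3.2.** *For every $k\ge0$, the space $\Gamma(X,\mathcal S(k))$ contains an irreducible $\mathbf H$-module whose highest weight $\mu$ satisfies $\mu+2\rho_H\in P$.*

*Proof.* Put $E=U(\mathfrak g)/U(\mathfrak g)\mathfrak h$ and $V_k=\Gamma(X,\mathcal O(k\gamma))$. A nonzero invariant section of $\mathcal S$ gives a homomorphism of $(\mathfrak g,\mathbf H)$-modules

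$$E\otimes V_k\to\Gamma(X,\mathcal S(k)).$$

Its image $S$ is nonzero because $\mathcal O(k\gamma)$ is globally generated. Among the highest weights of $\mathbf H$-types in $S$, choose $\mu$ so that $p=\mu+2\rho_H$ is as close as possible to $P$. Suppose that $p\notin P$.

Let $p_0$ be the point of $P$ nearest to $p$. Put $\beta=p-p_0$, regarded as a rational element of $\mathfrak t_H$. Then $p_0$ maximizes $\langle\cdot,\beta\rangle$ on $P$.

The element $\beta$ is dominant for $\mathfrak h$. Indeed, if $\langle\alpha,\beta\rangle<0$ for a positive root $\alpha$ of $\mathfrak h$, then $\langle p_0,\alpha^\vee\rangle>0$. The point $s_\alpha p_0\in P$ would then give a larger value than $p_0$.

Let $\mathfrak l$ be the centralizer of $\beta$ in $\mathfrak g$, and let $\mathfrak u$ be the sum of its positive eigenspaces. Put $\mathfrak l_H=\mathfrak l\cap\mathfrak h$, $\mathfrak u_H=\mathfrak u\cap\mathfrak h$ and $m=\dim\mathfrak u_H$. The space $H_m(\mathfrak u_H,S)$ contains the $\mathfrak l_H$-type $F$ of highest weight $\mu+2\rho(\mathfrak u_H)$. On $F$ the element $\beta$ acts by

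$$e=\langle p,\beta\rangle=\rho_{\mathfrak g}(\beta)+|\beta|^2>2\rho_{\mathfrak h}(\beta).\tag{3.1}$$

**Step 1.** *The natural map $H_m(\mathfrak u_H,S)\to H_m(\mathfrak u,S)$ is injective on the $F$-isotypic part.*

By the Hochschild–Serre spectral sequence for the subalgebra $\mathfrak u_H\subset\mathfrak u$, the kernel is built from subquotients of

$$H_a(\mathfrak u_H,S)\otimes{\textstyle\bigwedge^b}(\mathfrak u/\mathfrak u_H),\qquad b\ge1.$$

Suppose that $F$ occurs in one of these. By Kostant's theorem on $\mathfrak u_H$-homology, there are a highest weight $\mu'$ of $S$ and an element $y\in W_H$ such that

$$y(\mu'+\rho_H)=\mu+\rho_H-\varphi .$$

Here $\varphi$ is a weight of $\bigwedge^b(\mathfrak u/\mathfrak u_H)$, and $\rho_H-y\rho_H$ is a sum of distinct roots of $\mathfrak u_H$. Hence $y(\mu'+2\rho_H)=p-\psi$, where $\psi=\varphi+\rho_H-y\rho_H$ is a weight of $\bigwedge^j\mathfrak u$ for some $j\geq1$.

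Since $p_0$ maximizes $\beta$, it is the sum of $\rho(\mathfrak u)$ and a point of $\sum_{\delta(\beta)=0}[0,\frac12]\delta$. Subtracting $\psi$ replaces some terms $\delta/2$ of $\rho(\mathfrak u)$ by $-\delta/2$. Therefore $p_0-\psi\in P$.

This point is at distance $|\beta|$ from $p-\psi$. It is not the nearest point, because it does not maximize $\beta$ on $P$. Thus $\mu'+2\rho_H$ is strictly closer to $P$ than $p$ is, a contradiction.

**Step 2.** *A bound on eigenvalues.*

Filter the standard complex of $H_*(\mathfrak u,E)$ by the Poincaré–Birkhoff–Witt filtration. The graded complex is the Koszul complex of the linear map $\mathfrak u\to\mathfrak g/\mathfrak h$. Its homology is

$${\textstyle\bigwedge}\mathfrak u_H\otimes S\big(\mathfrak g/(\mathfrak u+\mathfrak h)\big).$$

Hence every eigenvalue of $\beta$ on $H_*(\mathfrak u,E)$ is at most $2\rho_{\mathfrak h}(\beta)$.

Let $C_\bullet$ be the Koszul complex on $E$ for generators of the maximal ideal of $Z(\mathfrak g)$ defined by $\lambda$. Its terms are sums of copies of $E$, so the same bound holds on $H_*(\mathfrak u,C_\bullet)$. Its homology modules have infinitesimal character $\lambda$.

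**Step 3.** *Comparison of infinitesimal characters.*

The map $C_\bullet\otimes V_k\to S$ has an $\mathbf H$-equivariant section in degree zero. So the map of Step 1 factors through $H_m(\mathfrak u,C_\bullet\otimes V_k)$.

Filter $V_k$ by $(\mathfrak l+\mathfrak u)$-submodules with irreducible quotients. For one such quotient $V'$, we obtain a simple $\mathfrak l$-module on which $\beta$ acts by $e$ and which is a subquotient of both

$$H_m(\mathfrak u,S)\quad\text{and}\quad H_m(\mathfrak u,C_\bullet)\otimes V'.$$

By the Casselman–Osborne theorem, its infinitesimal character is $w(\lambda+k\gamma)+\rho(\mathfrak u)$ for some $w\in W$. By the same theorem and Kostant's theorem on tensor products [Ko], we may write

$$w(\lambda+k\gamma)=w'\lambda+\delta',$$

where $w'\in W$ and $\delta'$ is a weight of $V'$. Moreover $e_0:=e-\langle\delta',\beta\rangle$ is an eigenvalue of $\beta$ on $H_m(\mathfrak u,C_\bullet)$.

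By (N1) there is a $\mathbb Q$-linear map $r:\mathbb C\to\mathbb Q$ with $r(1)=1$ that kills the coordinates of $\nu$. Applying $r$ gives

$$(\lambda_0-w^{-1}w'\lambda_0)+(k\gamma-w^{-1}\delta')=0.$$

Both brackets are nonnegative combinations of positive roots, so both vanish. Thus $\delta'=kw\gamma$, and

$$e_0=\langle w\lambda_0,\beta\rangle+\rho_{\mathfrak g}(\beta).$$

Step 2 gives $e_0\le2\rho_{\mathfrak h}(\beta)$, that is,

$$\langle w\lambda_0,\beta\rangle\le-\kappa(\beta)\le-\kappa_0|\beta|.$$

Since $|\varepsilon|<\kappa_0$, it follows that $\langle w\gamma,\beta\rangle<0$. Therefore $e\le e_0\le2\rho_{\mathfrak h}(\beta)$, which contradicts (3.1). ∎

*Proof of Theorem 3.1.* The polytope $P$ is bounded, so one irreducible $\mathbf H$-module $F$ occurs in $\Gamma(X,\mathcal S(k))$ for infinitely many $k$. Take an equivariant good filtration of $\mathcal S$. Then $\operatorname{Hom}_{\mathbf H}(F,\Gamma_*(\operatorname{gr}\mathcal S))$ is nonzero in infinitely many degrees $k$.

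This module is finitely generated over $\mathbb C[\mathfrak g^*\times V^*]^{\mathbf H}$. If the characteristic variety had no semistable point, the invariants of positive degree would act nilpotently on it. It would then vanish in large degrees, a contradiction. ∎

## 4. Twisted conormal bundles and semistable points

In Sections 4 and 5 we fix a character $\nu_0$ of $\mathbf T/\mathbf T^\vartheta$ that satisfies (N2). We put

$$\mathcal X=\{(x,\xi,t)\in X\times\mathfrak g^*\times\mathbb C:\ \xi|_{\mathfrak b_x}=t\nu_0\}.$$

The fiber $\mathcal X_t$ is a twisted cotangent bundle, and $\mathcal X_0=T^*X$. The moment map of $\mathbf H$ is $\Phi(x,\xi,t)=\xi|_{\mathfrak h}$. Let

$$\Omega=\{z\in\mathcal X:\ t\neq0,\ \Phi(z)=0,\ z\text{ is semistable}\}.$$

We identify $\mathfrak g^*$ with $\mathfrak g$ by a form invariant under $\mathbf G$ and $\theta$.

The map $\varpi:X\to\mathbb P(V^*)$ is the projection onto the partial flag variety whose Levi subalgebra $\mathfrak l$ has the real roots as its roots. By (N2), $\nu_0$ is regular for $\mathfrak l$. So for $t\ne0$, the fiber of $\mathcal X_t$ over a parabolic subalgebra $\mathfrak l+\mathfrak u$ is identified with the closed subvariety $\mathbf L\cdot t\nu_0+\mathfrak u$ of $\mathfrak g$. Hence

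$$\mathcal X|_{t\neq0}\to\mathfrak g^*\times\mathbb P(V^*)\times\mathbb C^\times\quad\text{is a closed embedding.}\tag{4.1}$$

### 4.1. Stabilizers

**Lemma 4.1.** *Every point of $\Omega$ has finite stabilizer in $\mathbf H$, and the orbit of its lift $(\xi,\hat x)$ is closed. In particular $\Phi|_{\mathcal X_t}$ is a submersion along $\Omega$.*

*Proof.* The closure of the orbit of a lift contains a closed orbit. By semistability and (4.1), that orbit also comes from a point $(x,\xi,t)\in\Omega$. Its stabilizer is reductive.

Suppose that this stabilizer contains a nontrivial torus $\mathbf S$. After conjugation we may assume $\mathfrak s\subset\mathfrak t_H$. The smallest flat containing $\mathfrak s$ acts trivially on $\mathfrak g^{\mathbf S}$. Let $c$ be a rational generator of a one-dimensional flat inside it.

Then $c$ fixes $\xi$. The torus $\mathbf S$ fixes $x$ by (4.1), so $c$ centralizes a Cartan subalgebra of $\mathfrak b_x$. Thus $c\in\mathfrak b_x$, and its image in $\mathfrak t$ is a multiple of an element of $\mathcal C$.

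We have $\langle\nu_0,c\rangle=0$ because $\Phi=0$. We also have $\langle\gamma,c\rangle=0$, since otherwise $c$ would contract $\hat x$ to $0$ while fixing $\xi$. The first equality is impossible if $\vartheta c=-c$, and the second is impossible if $\vartheta c\ne-c$.

So the closed orbits have dimension $\dim\mathbf H$, and therefore all the orbits are closed. By semistability, the stabilizer of a point of $\Omega$ acts on its lift through a finite group of scalars, so it is finite as well. ∎

**Lemma 4.2.** *Let $Y\subset\Omega\cap\mathcal X_1$ be an irreducible $\mathbf H$-stable subvariety that is Lagrangian in $\mathcal X_1$. Then a generic point of $Y$ has trivial stabilizer.*

*Proof.* Otherwise $\mathbf H\cdot Y^h$ is dense in $Y$ for some $h\ne1$ of finite order. At a suitable point $z\in Y^h$ we then have $T_zY=\mathfrak h z+T_zY^h$. So $h$ acts trivially on the Lagrangian subspace $T_zY/\mathfrak hz$ of the symplectic space $(\mathfrak hz)^\perp/\mathfrak hz$. A symplectic map of finite order that is trivial on a Lagrangian subspace is the identity. Thus $h$ is trivial on $(\mathfrak hz)^\perp/\mathfrak hz$.

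Consider the variety

$$\widehat\Omega=\{(x,\xi):\ \xi\text{ vanishes on }\mathfrak h\text{ and on }[\mathfrak b_x,\mathfrak b_x]\}.$$

By Lemma 4.1, it is smooth at $z$, and its map to $\mathfrak t^*$ is a submersion there. So $T_z\widehat\Omega/\mathfrak hz$ is an extension of $\mathfrak t^*$ by $(\mathfrak hz)^\perp/\mathfrak hz$, and $h$ acts trivially on it. Hence $\mathbf H\cdot\widehat\Omega^h$ contains a neighbourhood of $z$.

This neighbourhood contains points with $\xi$ regular semisimple, and at such points $\widehat\Omega\to\mathfrak h^\perp$ is étale. We obtain a nonempty open subset of $\mathfrak h^\perp$ with nontrivial stabilizers, contrary to (H2). ∎

### 4.2. The twisted conormal bundle of a datum

Fix a datum. For $x\in Q$ the parabolic subalgebra $\varpi(x)$ is $\theta_s$-stable, so the orbit $\varpi(Q)$ is closed. We put

$$\overline Q=\varpi^{-1}\varpi(Q),\qquad\Lambda=\{(x,\xi,t)\in\mathcal X:\ x\in Q,\ \xi|_{\mathfrak k}=0,\ t\neq0\}.$$

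The variety $\Lambda$ is an affine bundle over $Q\times\mathbb C^\times$. Each fiber $\Lambda_t$ is Lagrangian in $\mathcal X_t$.

**Lemma 4.3.** *If $x\in\overline Q$ and $\nu_0$ vanishes on $\mathfrak k\cap\mathfrak b_x$, then $x\in Q$. In particular, replacing $Q$ by $\overline Q$ does not change $\Lambda$.*

*Proof.* Let $\mathfrak l$ be a $\theta_s$-stable Levi subalgebra of $\varpi(x)$. The involution of $\mathfrak t$ induced at $x$ is $w\vartheta$, with $w$ in the Weyl group of $\mathfrak l$. The hypothesis says that $w\vartheta\nu_0=-\nu_0$, that is, $w\nu_0=\nu_0$. Since $\nu_0$ is regular for $\mathfrak l$, we get $w=1$.

Thus $\mathfrak b_x\cap\mathfrak l$ is opposite to its image under $\theta_s$. Such Borel subalgebras form the unique open orbit in the fiber of $\varpi$, and this orbit lies in $Q$. ∎

**Lemma 4.4.** *For $t\ne0$ there is a unique automorphism $\sigma$ of $\mathcal X_t$ lying over $-\theta_s$ on $\mathfrak g$. It satisfies $\sigma(gz)=\theta_s(g)\sigma(z)$, and it fixes $\Lambda_t$ pointwise.*

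*Proof.* The map $\mathcal X_t\to\mathfrak g$ is injective on the dense set where $\xi$ is regular. This gives uniqueness.

Take $x\in Q$ and a $\theta_s$-stable Cartan subalgebra of $\mathfrak b_x$, and regard $\nu_0$ as an element of it. Let $\mathbf M$ be the centralizer of $\nu_0$. It has no real roots, so its Borel subgroup $\mathbf B_M=\mathbf B_x\cap\mathbf M$ is $\theta_s$-stable. Let $\mathfrak n_M$ be the nilradical of $\mathfrak b_M$. We have

$$\mathcal X_t\simeq\mathbf G\times^{\mathbf B_M}(t\nu_0+\mathfrak n_M),$$

and we define $\sigma[g,\eta]=[\theta_s(g),-\theta_s\eta]$.

Let $\mathfrak n$ be the nilradical of $\mathfrak b_x$, and put $\mathfrak u=\mathfrak n\cap\theta_s\mathfrak n$. The fiber of $\Lambda_t$ over $x$ is $t\nu_0+\mathfrak u\cap\mathfrak p$. Since $t\nu_0+\mathfrak u=\exp(\mathfrak u)\cdot(t\nu_0+\mathfrak n_M)$, we have $\sigma(x,\xi)=(x,-\theta_s\xi)$ for $\xi\in t\nu_0+\mathfrak u$. So $\sigma$ fixes this fiber, and by $\mathbf K$-equivariance it fixes $\Lambda_t$. ∎

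**Proposition 4.5.** *Put $Z=\Lambda\cap\Omega$.*

1. *The map $\Phi:\Lambda\to\mathfrak p_H^*$ is a submersion along $Z$. So the equations $\Phi=0$ define $Z$ as a smooth scheme of dimension $n+1-\dim\mathfrak p_H$.*
2. *Let $Z'$ be attached to a second datum $(s',Q',\chi')$. Suppose that $z\in Z$ has trivial stabilizer and that $hz\in Z'$ for some $h\in\mathbf H$. Then $s'=hs\theta(h)^{-1}$ and $Q'=hQ$. In particular, if the two data coincide, then $h\in\mathbf K_H$.*

*Proof.* (1) Let $y\in\mathfrak p_H$, and suppose that $d\langle\Phi,y\rangle$ vanishes on $T_z\Lambda_t$. Since $\Lambda_t$ is Lagrangian, $yz\in T_z\Lambda_t$. So $\sigma$ fixes $yz$. But $\sigma(yz)=\theta_s(y)z=-yz$. Hence $yz=0$, and $y=0$ by Lemma 4.1.

(2) Replacing the first datum by its translate under $h$, we may assume that $h=1$. The involutions $\sigma$ and $\sigma'$ of the two data both fix $z$. Their product lies over $\theta_{s'}\theta_s=\operatorname{Ad}(s's^{-1})$, so it is the action of $s's^{-1}\in\mathbf H$. The stabilizer of $z$ is trivial, so $s'=s$. The orbits $Q$ and $Q'$ then have a point in common, and hence coincide. ∎

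## 5. Characteristic cycles with a parameter

Let $\mathbb F=\mathbb C(t)$. Fix $\nu_1\in\mathfrak a^*$ such that the $\mathbb F$-valued parameter $\nu(t)=\nu_1+t\nu_0$ satisfies (N1). The constructions of Section 2 make sense over $\mathbb F$ and over its algebraic closure $\overline{\mathbb F}$. The aim of this section is the following theorem.

**Theorem 5.1.** *For pairwise inequivalent data, every simple semistable module over $\overline{\mathbb F}$ occurs at most once in $\bigoplus_i\operatorname{Av}\mathcal M_{i,\nu(t)}$.*

Let $\mathcal D[t]$ be the sheaf of twisted differential operators over $\mathbb C[t]$ with parameter $\lambda_0+\nu(t)$. We filter it so that $t$ has degree one. With the appropriate sign convention, its graded sheaf is $\mathcal O_{\mathcal X}$.

A *lattice* in a coherent module $\mathcal N$ over $\mathbb F$ is a coherent $\mathcal D[t]$-submodule that spans $\mathcal N$. Any lattice embeds in any other, with cokernel killed by a nonzero polynomial in $t$. Hence the characteristic variety

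$$\operatorname{Ch}^\sharp(\mathcal N)\subset\mathcal X$$

of a lattice does not depend on the lattice. The same is true of the multiplicities of its components that meet $\{t\ne0\}$.

The variety $\operatorname{Ch}^\sharp(\mathcal N)$ is stable under scaling $(\xi,t)$. It contains the corresponding variety of every subquotient. If $\mathcal N$ is $\mathbf H$-equivariant, it lies in $\Phi^{-1}(0)$.

### 5.1. The fiber at $t=0$

Fix a datum, and put $\mathcal M=\mathcal M_{\nu(t)}$ and $\mathcal N=\operatorname{Av}\mathcal M$.

**Lemma 5.2.** *The set $\operatorname{Ch}^\sharp(\mathcal N)\cap\{t=0\}$ has dimension at most $n$.*

*Proof.* The statement is local on $X$, so we trivialize the twist. Then $\mathcal N=\mathcal H^0a_+(\mathcal Ef^t)$. Here $a$ is defined on an open subset $Y$ of $\mathbf H\times^{\mathbf K_H}Q$, and $\mathcal E$ is a regular connection of rank one. The invertible function $f$ comes from the $\mathbf K$-invariant section of $\mathcal O(\nu_0)|_Q$.

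Choose a smooth variety $\overline Y\supset Y$, with normal crossing boundary $x_1\cdots x_l=0$, to which $a$ extends as a proper map. The direct image of $\mathcal Ef^t$ on $\overline Y$ has a lattice generated by a logarithmic extension of $\mathcal E$ with sufficiently high poles. A local generator $e$ satisfies

$$x_i\partial_ie=(a_i+b_it)e\quad(i\le l),\qquad\partial_je=(a_j+b_jt)e\quad(j>l),$$

with regular functions as coefficients. At $t=0$, its characteristic variety therefore lies in the union of the conormal bundles to the strata.

Now apply Kashiwara's estimate for proper direct images [Ka]. It is proved by passing to graded complexes, and it holds unchanged with the central variable $t$. It shows that $\operatorname{Ch}^\sharp(\mathcal N)\cap\{t=0\}$ lies in the image of this isotropic set under the cotangent correspondence. That image is isotropic. ∎

It follows that $\dim\operatorname{Ch}^\sharp(\mathcal N)\le n+1$. By the involutivity of characteristic varieties, each component meeting $\Omega$ has dimension $n+1$ and has Lagrangian fibers over $t\ne0$. By Lemma 4.2, its generic point has trivial stabilizer. The multiplicities of these components are additive along a composition series of $\mathcal N$.

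**Fact 5.3** (Gabber; see [Bj, Appendix IV]). *Consider a finitely generated module over a filtered ring whose graded ring is the coordinate ring of a smooth variety. If all its nonzero submodules have characteristic varieties of the same dimension, then its characteristic variety is equidimensional.*

**Proposition 5.4.** *If $\mathcal S$ is a semistable subquotient of $\mathcal N$, then $\operatorname{Ch}^\sharp(\mathcal S)$ meets $\Omega$.*

*Proof.* Let $\mathcal S_0$ be a lattice with a good filtration $F$. The $\mathbb F$-spans of the $F_p$ form a good filtration of $\mathcal S$ in the usual sense. Its graded module is a quotient of $(\operatorname{gr}\mathcal S_0/t\operatorname{gr}\mathcal S_0)\otimes_{\mathbb C}\mathbb F$. Hence $\operatorname{Ch}^\sharp(\mathcal S)$ contains a semistable point $z$ with $t=0$.

On an affine open subset of $X$, let $\mathcal S'$ be a nonzero submodule of $\mathcal S_0$. It has no $\mathbb C[t]$-torsion. By generic freeness, $\mathcal S'/(t-b)\mathcal S'\ne0$ for some $b\in\mathbb C$. This quotient has dimension at least $n$ by Bernstein's inequality. Its dimension is smaller than that of $\mathcal S'$, since it is the cokernel of an injective endomorphism. Thus $\mathcal S'$ has dimension $n+1$.

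By Fact 5.3, a component of $\operatorname{Ch}^\sharp(\mathcal S)$ through $z$ has dimension $n+1$. By Lemma 5.2 it is not contained in $\{t=0\}$. Since semistability is an open condition, it meets $\Omega$. ∎

### 5.2. The cycle on the semistable locus

The map $a$ is not proper, so the usual formula for the characteristic cycle of a direct image does not apply to it. We read off the cycle from invariant sections instead.

Grade $U(\mathfrak g\ltimes V)[t]$ by the degree in $V$, and filter it by the degree in $\mathfrak g$ and $t$. Its associated graded ring is $R=\mathbb C[\mathfrak g^*\times V^*\times\mathbb C]$. We put

$$\mathcal A=U(\mathfrak g\ltimes V)^{\mathbf H}[t],\qquad\mathfrak M=\operatorname{Proj}R^{\mathbf H}.$$

By Lemma 4.1, the fibers of the natural map $q:\Omega\to\mathfrak M$ are single orbits.

Let $\eta$ be a scheme point of $\mathfrak M$ at which $t\ne0$. For a finitely generated graded $\mathcal A$-module $N$, let $m_\eta(N)\in\mathbb N\cup\{\infty\}$ be the length at $\eta$ of the sheaf attached to $\operatorname{gr}N$. This number is independent of the good filtration and is additive in exact sequences. It vanishes on modules killed by a nonzero polynomial in $t$. Therefore

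$$m_\eta(N)\ \text{depends only on}\ N\otimes_{\mathbb C[t]}\mathbb F.\tag{5.1}$$

**Lemma 5.5.** *Let $\mathcal L$ be a coherent $\mathcal D[t]$-module with a good filtration. Then $\operatorname{gr}\Gamma_*(\mathcal L)\subset\Gamma_*(\operatorname{gr}\mathcal L)$ are finitely generated $R$-modules. They become equal after inverting $tv$, for any $v\in V$.*

*Proof.* The map $\mathcal X\to\mathfrak g^*\times\mathbb P(V^*)\times\mathbb C$ is proper. So the modules $H^i_*=\bigoplus_{k\geq0}H^i(X,\operatorname{gr}\mathcal L(k))$ are finitely generated over $R$.

In the spectral sequence of the filtration, the boundaries form an increasing chain of submodules of $H^1_*$, and this chain stabilizes. Hence the quotient $\Gamma_*(\operatorname{gr}\mathcal L)/\operatorname{gr}\Gamma_*(\mathcal L)$ has a finite filtration by subquotients of $H^1_*$. By (4.1), the subset $\{tv\ne0\}$ of $\mathcal X$ is affine. So $H^1_*$ vanishes after inverting $tv$. ∎

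**Fact 5.6** (Luna [Lu]). *Let $\mathbf H\rtimes\langle\sigma\rangle$ act linearly on a vector space $E$, where $\sigma$ is an involution. Then $\mathbb C[E^\sigma]^{\mathbf H^\sigma}$ is a finite module over $\mathbb C[E]^{\mathbf H}$.*

**Proposition 5.7.** *Let $Y$ be an irreducible component of $\operatorname{Ch}^\sharp(\mathcal N)\cap\Omega$. Then $Y$ has multiplicity one, and a generic $\mathbf H$-orbit in $Y$ meets $Z$.*

*Proof.* Let $\eta$ be the generic point of $q(Y)$. Its closure has dimension $n+1-\dim\mathbf H$.

**Step 1.** Take an equivariant lattice $\mathcal N_0\subset\mathcal N$ with an equivariant good filtration. By Lemma 5.5, the sheaf attached to $\operatorname{gr}\Gamma_*(\mathcal N_0)^{\mathbf H}$ equals $(q_*\operatorname{gr}\mathcal N_0|_\Omega)^{\mathbf H}$ over $t\ne0$. A generic point of $Y$ has a closed orbit and trivial stabilizer. By Luna's slice theorem, $\Omega\to q(\Omega)$ is a principal bundle near that point. Hence the multiplicity of $Y$ is

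$$m_\eta\big(\Gamma_*(\mathcal N_0)^{\mathbf H}\big).$$

**Step 2.** We construct a lattice in $\mathcal M$. Away from $\overline Q\smallsetminus Q$, the module $\mathcal M$ is the direct image of a rank one connection under a closed embedding. Extend the lowest piece of its usual filtration to a coherent $\mathbf K$-equivariant $\mathcal O_X$-submodule. Let $\mathcal M_0$ be the $\mathcal D[t]$-module generated by this submodule, with the filtration it generates.

The quotient $\mathcal M/\mathbb F\mathcal M_0$ is equivariant and is supported on $\overline Q\smallsetminus Q$. An orbit carrying an equivariant connection for the parameter $\lambda_0+\nu(t)$ must satisfy $\nu_0|_{\mathfrak k\cap\mathfrak b_x}=0$. By Lemma 4.3 the quotient is zero, so $\mathcal M_0$ is a lattice.

The sheaf $\operatorname{gr}\mathcal M_0$ is supported where $x\in\overline Q$ and $\xi|_{\mathfrak k}=0$. By Lemma 4.3 again, its restriction to $t\ne0$ is a line bundle on $\Lambda$.

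**Step 3.** Give $N=H_0(\mathfrak h,\mathbf K_H;\Gamma_*(\mathcal M_0))$ the quotient filtration. Then $\operatorname{gr}N$ is a quotient of

$$N'=\big(\operatorname{gr}\Gamma_*(\mathcal M_0)\,/\,\mathfrak h\cdot\operatorname{gr}\Gamma_*(\mathcal M_0)\big)^{\mathbf K_H}.$$

We claim that $N'$ is finitely generated over $R^{\mathbf H}$. For $x\in Q$, both the parabolic subgroup $\varpi(x)$ and its character $\gamma$ are $\theta_s$-stable. So $V^*$ has an involution $\theta_V$ that intertwines $\theta_s$ and fixes $\hat x$. It commutes with $\mathbf K$, and hence fixes $\hat x$ for all $x\in\overline Q$.

Put $E=\mathfrak g^*\times V^*$ and $\sigma=(-\theta_s,\theta_V)$. The finitely generated $R$-module $\operatorname{gr}\Gamma_*(\mathcal M_0)$ is killed by a power of the ideal of $E^\sigma\times\mathbb C$. The claim therefore follows from Fact 5.6.

Consequently $N$ is finitely generated over $\mathcal A$, and its filtration is good. By Lemma 2.7 and (5.1), the multiplicity of $Y$ equals $m_\eta(N)$. This is at most the length of $N'$ at $\eta$.

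**Step 4.** By Lemma 5.5 and Proposition 4.5(1), the sheaf of $N'$ over $t\ne0$ is $(q_*\mathcal B)^{\mathbf K_H}$, where $\mathcal B$ is a line bundle on the smooth variety $Z$. Since the multiplicity of $Y$ is positive, $\eta$ lies in the closure of $q(Z)$. Now

$$\dim Z/\mathbf K_H=n+1-\dim\mathbf H,$$

so $\eta$ is a generic point of $q(Z)$. This proves that a generic orbit in $Y$ meets $Z$.

By Proposition 4.5(2), the map $Z/\mathbf K_H\to q(Z)$ is injective over a neighbourhood of $\eta$, and hence birational there. The invariants of a line bundle have generic rank at most one. So the length of $N'$ at $\eta$ is at most one. ∎

*Proof of Theorem 5.1.* By Propositions 5.7 and 4.5(2), no component meeting $\Omega$ belongs to two inequivalent data. Hence the characteristic cycle of $\bigoplus_i\operatorname{Av}\mathcal M_{i,\nu(t)}$ is reduced on $\Omega$. By Proposition 5.4, each semistable composition factor over $\mathbb F$ contributes to this cycle. So each such factor occurs once.

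It remains to extend scalars. The endomorphisms of a simple holonomic module over $\mathbb F$ form a finite-dimensional division algebra over $\mathbb C(t)$. By Tsen's theorem this algebra is a field. So over $\overline{\mathbb F}$ the module splits into pairwise non-isomorphic simple modules. Non-isomorphic simple modules over $\mathbb F$ have no common constituent over $\overline{\mathbb F}$, and a module with a semistable constituent is semistable. The theorem follows. ∎

## 6. Specialization of the continuous parameter

Fix finitely many pairwise inequivalent data. Call $\nu\in\mathfrak a^*$ *exceptional* if some simple semistable module occurs at least twice in $\bigoplus_i\operatorname{Av}\mathcal M_{i,\nu}$.

**Theorem 6.1.** *A parameter satisfying (N1) and (N2) is not exceptional.*

Reductive subgroups and involutions are rigid, so we may assume that the groups and the data are defined over $\overline{\mathbb Q}$. Use a basis of the character lattice of $\mathbf T/\mathbf T^\vartheta$ to identify $\mathfrak a^*$ with $\mathbb C^l$. Put $\mathbf e(\nu)=\exp(2\pi\sqrt{-1}\,\nu)\in(\mathbb C^\times)^l$.

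**Lemma 6.2.**

1. *The set of exceptional parameters is stable under $\operatorname{Aut}(\mathbb C/\overline{\mathbb Q})$.*
2. *It is the inverse image under $\mathbf e$ of a subset of $(\mathbb C^\times)^l$ that is stable under $\operatorname{Aut}(\mathbb C/\overline{\mathbb Q})$.*

*Proof.* (1) The construction of the $\mathcal D$-modules and the semistable locus are defined over $\overline{\mathbb Q}$.

(2) Pull back to the $\mathbf T$-torsor $\mathbf G/\mathbf N\to X$, and let $\widetilde Q$ be the inverse image of $Q$. Under the Riemann–Hilbert correspondence, $\operatorname{Av}\mathcal M_\nu$ becomes the zeroth perverse direct image of a shifted local system of rank one on $\mathbf H\times^{\mathbf K_H}\widetilde Q$.

This local system is the product of a fixed one of finite order and the pullback of the local system on $\mathbf T/\mathbf T^\vartheta$ with monodromy $\mathbf e(\nu)^{\pm1}$. An automorphism of the coefficient field $\mathbb C$ commutes with perverse direct images. It also preserves composition multiplicities and microsupports. This proves (2). ∎

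**Fact 6.3** ([Si]). *Let $Y\subset\mathbb C^l$ and $Y'\subset(\mathbb C^\times)^l$ be irreducible closed subvarieties defined over $\overline{\mathbb Q}$. Suppose that $\dim Y=\dim Y'$ and $\mathbf e(Y)\subset Y'$. Then $Y$ is an affine subspace defined over $\mathbb Q$.*

Indeed, Ax's theorem [Ax] shows that $Y$ is a translate of a rational linear subspace. The Gelfond–Schneider theorem then shows that the translation is rational.

*Proof of Theorem 6.1.* Suppose that $\nu$ is exceptional. The group $\operatorname{Aut}(\mathbb C/\overline{\mathbb Q})$ acts transitively on the generic points of an irreducible $\overline{\mathbb Q}$-variety. By Lemma 6.2(1), all generic points of the $\overline{\mathbb Q}$-Zariski closure of $\nu$ are therefore exceptional. Among the irreducible $\overline{\mathbb Q}$-subvarieties that contain $\nu$ and have exceptional generic points, choose $Y$ of maximal dimension.

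Let $Y'$ be the $\overline{\mathbb Q}$-Zariski closure of $\mathbf e(Y)$. By Baire's theorem, some generic point of $Y$ maps to a generic point of $Y'$. By Lemma 6.2(2), every parameter lying over a generic point of $Y'$ is exceptional.

Take an irreducible analytic component of $\mathbf e^{-1}(Y')$ containing $Y$, and let $Y''$ be its $\overline{\mathbb Q}$-Zariski closure. By Baire's theorem again, the generic points of $Y''$ are exceptional. Since $\dim Y\le\dim Y'\le\dim Y''$, maximality gives $\dim Y=\dim Y'$. By Fact 6.3, $Y$ is a rational affine subspace. It contains $\nu$, so by (N1) it is a linear subspace.

By (N2), $Y$ is contained in no wall. Choose an integral point $\nu_0\in Y$ on no wall, with $\nu_0\ne0$ if $Y\ne0$.

If $Y=0$, take $\nu_1=0$. Extension of scalars shows that the constant parameter $\nu(t)=0$ is exceptional over $\overline{\mathbb F}$.

If $Y\ne0$, write a generic point of $Y$ as $\nu_1+\tau\nu_0$, with $\nu_1$ in a rational complement of $\mathbb C\nu_0$ in $Y$. This point satisfies (N1), and $\tau$ is transcendental over $\overline{\mathbb Q}(\nu_1)$. So there is a field isomorphism $\mathbb C\simeq\overline{\mathbb F}$ over $\overline{\mathbb Q}(\nu_1)$ that sends $\tau$ to $t$. It shows that $\nu(t)=\nu_1+t\nu_0$ satisfies (N1) and is exceptional over $\overline{\mathbb F}$.

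In both cases we have contradicted Theorem 5.1. ∎

This completes the proof of Theorem 2.5, and hence of Theorems 1.1 and 1.2.

## References

- [AC] J. Adams, F. du Cloux, Algorithms for representation theory of real reductive groups, *J. Inst. Math. Jussieu* 8 (2009).
- [AT] J. Adams, O. Taïbi, Galois and Cartan cohomology of real groups, *Duke Math. J.* 167 (2018).
- [AG] A. Aizenbud, D. Gourevitch, Multiplicity one theorem for $(GL_{n+1}(\mathbb R),GL_n(\mathbb R))$, *Selecta Math.* 15 (2009).
- [Ax] J. Ax, On Schanuel's conjectures, *Ann. of Math.* 93 (1971).
- [BB] A. Beilinson, J. Bernstein, Localisation de $\mathfrak g$-modules, *C. R. Acad. Sci. Paris* 292 (1981).
- [BP] R. Beuzart-Plessis, A local trace formula for the Gan–Gross–Prasad conjecture for unitary groups: the archimedean case, *Astérisque* 418 (2020).
- [Bj] J.-E. Björk, *Analytic $\mathcal D$-Modules and Applications*, Kluwer, 1993.
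- [BPW] T. Braden, N. Proudfoot, B. Webster, Quantizations of conical symplectic resolutions I, *Astérisque* 384 (2016).
- [GGP] W. T. Gan, B. Gross, D. Prasad, Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups, *Astérisque* 346 (2012).
- [Gi] V. Ginzburg, Characteristic varieties and vanishing cycles, *Invent. Math.* 84 (1986).
- [GP] B. Gross, D. Prasad, On the decomposition of a representation of $SO_n$ when restricted to $SO_{n-1}$, *Canad. J. Math.* 44 (1992).
- [He] H. He, On the Gan–Gross–Prasad conjecture for $U(p,q)$, *Invent. Math.* 209 (2017).
- [HMSW] H. Hecht, D. Miličić, W. Schmid, J. Wolf, Localization and standard modules for real semisimple Lie groups I, *Invent. Math.* 90 (1987).
- [Ja] F. Januszewski, Multiplicity one for Harish-Chandra modules and automatic continuity, arXiv:2612.49099.
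- [Ka] M. Kashiwara, $B$-functions and holonomic systems, *Invent. Math.* 38 (1976).
- [Ki1] M. Kitagawa, Family of $\mathcal D$-modules and representations with a boundedness property, *Represent. Theory* 27 (2023).
- [Ki2] M. Kitagawa, Uniformly bounded multiplicities, polynomial identities and coisotropic actions, arXiv:2109.05555.
- [Ki3] M. Kitagawa, Construction of irreducible $\mathcal U(\mathfrak g)^{G'}$-modules and discretely decomposable restrictions, arXiv:2410.17125.
- [KV] A. Knapp, D. Vogan, *Cohomological Induction and Unitary Representations*, Princeton Univ. Press, 1995.
- [Kn] F. Knop, A Harish-Chandra homomorphism for reductive group actions, *Ann. of Math.* 140 (1994).
- [KO] T. Kobayashi, T. Oshima, Finite multiplicity theorems for induction and restriction, *Adv. Math.* 248 (2013).
- [KS] T. Kobayashi, B. Speh, Symmetry breaking for representations of rank one orthogonal groups, *Mem. Amer. Math. Soc.* 238 (2015); arXiv:1310.3213.
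- [Ko] B. Kostant, On the tensor product of a finite and an infinite dimensional representation, *J. Funct. Anal.* 20 (1975).
- [LM] J. Lepowsky, G. McCollum, On the determination of irreducible modules by restriction to a subalgebra, *Trans. Amer. Math. Soc.* 176 (1973).
- [Lu] D. Luna, Adhérences d'orbite et invariants, *Invent. Math.* 29 (1975).
- [Luo] Z. Luo, A local trace formula for the local Gan–Gross–Prasad conjecture for special orthogonal groups, arXiv:2009.13947.
- [MN] K. McGerty, T. Nevins, Compatibility of $t$-structures for quantum symplectic resolutions, *Duke Math. J.* 165 (2016).
- [Re] J. Repka, Tensor products of unitary representations of $SL_2(\mathbb R)$, *Amer. J. Math.* 100 (1978).
- [Si] C. Simpson, Subspaces of moduli spaces of rank one local systems, *Ann. Sci. École Norm. Sup.* 26 (1993).
- [SV] Š. Špenko, M. Van den Bergh, Non-commutative resolutions of quotient singularities for reductive groups, *Invent. Math.* 210 (2017).
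- [SZ] B. Sun, C.-B. Zhu, Multiplicity one theorems: the Archimedean case, *Ann. of Math.* 175 (2012).
- [Vo] D. Vogan, *Representations of Real Reductive Lie Groups*, Birkhäuser, 1981.
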